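\documentclass{article}
\usepackage{amssymb,amsmath}
\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\h{\mathbb{H}}
\def\s{\mathbb{S}}
\def\z{\mathsf{z}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\Hom{\mathrm{Hom}}
\def\Area{\mathrm{Area}}
\def\pf{\noindent{\it Proof:\/} }
\def\fin{$_{\diamondsuit}$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\begin{document}

\title{A Thomas--Yau theorem\\ in the complex hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove existence and uniqueness of minimal Lagrangian representatives for the rank one objects of the Fukaya category of $\c\h^2$, in its sheaf model. For a generic graded Legendrian link at infinity, every simple sheaf over a finite field is the boundary value of a unique brane on a unique immersed minimal Lagrangian surface. These surfaces are finite in number, and they are counted, without signs, by the graded ruling polynomial of the link.
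\end{abstract}

\section{Introduction}

R. Thomas and S.T. Yau proposed in [TY] that special Lagrangian submanifolds should be canonical representatives of stable Lagrangians. In the form given to this conjecture by D. Joyce [J], one starts from an object of the Fukaya category, and its representative may be immersed and may carry a bounding cochain. There is a general argument for uniqueness ([TY], [IJO]). Existence is much harder, and the cases we know above dimension one use a symmetry or a product structure (see [LO], [L]). The same question can be asked in a K\"ahler--Einstein manifold of negative curvature. There minimal Lagrangian submanifolds are strictly stable [O] and persist under small deformations [LP], and the geodesics of hyperbolic surfaces suggest that no stability condition should be needed.

The first space in which to test this is complex hyperbolic space, where even examples are scarce. I. Castro, C.R. Montealegre and F. Urbano [CMU] classified three families of cohomogeneity one, and J. Loftin and I. McIntosh [LM] constructed equivariant surfaces near $\r\h^2$. J. Bernstein and A. Bhattacharya [BB] showed that a sufficiently regular example has Legendrian boundary at infinity, and remarked that few are known.

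In this paper we establish the conjectural picture in $\c\h^2$ for objects of rank one. Fix a graded Legendrian link $\Lambda$ in the sphere at infinity. We use the sheaf model of the Fukaya category. Its rank one objects with boundary $\Lambda$ are the simple sheaves on the plane with singular support in $\Lambda$, or equivalently the augmentations of $\Lambda$ [NRSSZ]. A brane on an immersed exact Lagrangian surface is a simple sheaf on its Legendrian lift; it plays the role of a local system with a bounding cochain. Our main result is Theorem 4:

\medskip
{\em For generic $\Lambda$, every rank one object over a finite field is the boundary value of a brane on an immersed minimal Lagrangian surface asymptotic to $\Lambda$. The surface and the brane are unique.}
\medskip

No symmetry, smallness or stability is assumed, and the object determines the topology of the surface. Y. Pan and D. Rutherford [PR] proved that every graded augmentation over $\mathbb{Z}/2$ comes from some immersed Lagrangian filling. Theorem 4 shows that the geometry selects a canonical one.

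Existence is proved by counting. Theorem 3 says that {\em the number of graded minimal Lagrangian surfaces asymptotic to $\Lambda$ with Euler characteristic $\chi$ is the number of graded normal rulings of $\Lambda$ with Euler characteristic $\chi$.} In section 7 we show that different branes on these surfaces give different objects, and that there are as many branes as objects.

The count is a degree, as in the work of B. White [Wh], S. Alexakis and R. Mazzeo [AM] and J. Fine [F]. Fine used twistor lifts to count minimal discs in $\r\h^4$ with signs, and suggested a relation with the HOMFLYPT polynomial. Skein relations for counts of holomorphic curves appear in [EkS]. Here all the signs turn out to be positive, and two of the families of [CMU] are the local models from which we obtain the skein relation. In section 7 we use the index argument of [TY], the doubling construction of S. Guillermou [G], the filtration of morphisms by Reeb chords (see [Li]) and the count of objects in [NRSS].

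\section{Preliminaries}

\subsection{The complex hyperbolic plane}

Let $X=\c\h^2$ be the unit ball of $\c^2$ with the metric $g$ of holomorphic sectional curvature $-4$, so that ${\rm Ric}=-6g$. Let $\omega$ be the K\"ahler form, $r$ the distance to the origin $o$ and $\rho=\cosh r$. We write points as $w=[W]$, where $|W_1|^2+|W_2|^2-|W_3|^2=-1$. If $\alpha_0$ is the standard contact form of $\s^3$, then
\begin{equation}\label{polar}
g=dr^2+\sinh^2r\,g_{\s^3}+\sinh^4r\,\alpha_0^2,\qquad \omega=\tfrac12d(\sinh^2r\,\alpha_0).
\end{equation}
In the Siegel model $\{\Im\zeta_2>|\zeta_1|^2\}$ we put $\zeta_1=x+iy$ and $\zeta_2=4z-2xy+i(|\zeta_1|^2+1/\tau)$. Then $X=\r^3\times\r^+$, $\s^3=\r^3\cup\{\infty\}$, and
\[
\omega=d\lambda,\qquad\lambda=\tau(dz-y\,dx).
\]
The dilations $\delta_c(x,y,z,\tau)=(cx,cy,c^2z,\tau/c^2)$ are isometries. They translate the geodesic from $0$ to $\infty$, which we call the axis and which we take to contain $o$. A {\em plane} is a totally geodesic Lagrangian $\r\h^2$, and its boundary is an {\em $\r$-circle}. The $x$-axis and the $y$-axis are $\r$-circles, and their union is the {\em cross}.

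A {\em contour} is an oriented closed $1$-chain $\Gamma\subset\s^3$ made of finitely many Legendrian arcs. Its visual length $\ell_p(\Gamma)$ is its Euclidean length after $p\in X$ has been moved to $o$:
\[
\ell_p(\Gamma)=\int_\Gamma\frac{(1-|p|^2)^{1/2}}{|1-\langle w,p\rangle|}\,|dw|,\qquad \ell(\Gamma)=\sup_p\ell_p(\Gamma).
\]
We write $\Gamma_n\to\Gamma$ if $\ell(\Gamma_n)$ is bounded, $\Gamma_n$ converges to $\Gamma$ as a current, and $\ell_p(\Gamma_n)\to\ell_p(\Gamma)$ for all $p$. We will use three families of contours.
\begin{description}
\item[(A)] A compact family of smooth Legendrian links.
\item[(B)] A {\em crossed link}. This is smooth and embedded except at one point, $0$ or $\infty$, near which it coincides with the cross.
\item[(C)] The smooth links $O\#_cT$ for small $c$. Here $O$ and $T$ are crossed links singular at $0$ and $\infty$ respectively, and the part of $O$ near $0$ is replaced by $\delta_cT$.
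\end{description}
The {\em centres} of these families are $o$ and, in case (C), also $\delta_co$.

In each family the length inside a Heisenberg ball is at most a constant times its radius. So $\ell$ is bounded, and no length is lost at a point in a limit. Also, a smooth Legendrian arc dilated about one of its points converges to an $\r$-circle. Hence, {\em if points $p_n$ go infinitely far from the centres and are moved to $o$ by isometries, a subsequence of the contours converges to zero, to an $\r$-circle or to a copy of the cross.}

\subsection{Minimal surfaces and their twistor lifts}

Let $\cZ$ be the bundle of positive orthogonal complex structures $I\neq\pm J$ on $TX$. Let $\Omega$ be $d\zeta_1\wedge d\zeta_2$, multiplied by a constant phase and normalized by $|\Re\Omega|=|\omega|$. The K\"ahler form of $I$ is $\tanh s\,\omega+{\rm sech}\,s\,\Re(e^{-i\theta}\Omega)$, so $\cZ=X\times\r\times\r/2\pi\mathbb{Z}$.

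An oriented surface $f:\Sigma\to X$ without complex points has a {\em lift} $u:\Sigma\to\cZ$, for which its tangent planes are complex lines. We have $f^*\omega=\tanh s\,dA$. So $f$ is Lagrangian when $s=0$, and then $\theta$ is its Lagrangian angle. The connection form of the canonical bundle is $\alpha=d\theta+6\lambda$. If $H$ is the trace of the second fundamental form $\sigma$, then (see [Wo])
\begin{equation}\label{angle}
*ds=u^*\alpha+O(|H|\cosh s),\qquad\mbox{and}\quad\Delta s=6\tanh s\quad\mbox{if }H=0.
\end{equation}
In particular $d\theta=-6\lambda$ on a minimal Lagrangian surface.

For each metric $e^{2\phi}g$ there is an almost complex structure on $\cZ$ whose holomorphic curves, apart from those in a fibre, are the lifts of the branched minimal immersions [ES]. At an immersed point the Cauchy--Riemann equation has a horizontal part, which says that the tangent plane is complex for $I$, and a vertical part, which says that $H=2\nabla^\perp\phi$. The derivative of the horizontal part with respect to $I$ is an isomorphism from the vertical line onto the $(0,1)$-forms with values in the normal bundle.

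Let $f$ be minimal Lagrangian, and identify a normal field $\Xi$ with $\beta=\omega(\Xi,df)$. The Jacobi operator is [O]
\begin{equation}\label{jacobi}
dd^*+d^*d+6=\nabla^*\nabla+5-|\sigma|^2/2,
\end{equation}
and the variation of the lift satisfies $ds(\Xi)=*d\beta$ and $\alpha(\Xi)=\pm d^*\beta$. A horizontal lift $W$ of $f$ satisfies $\Delta W=2W$ and forms a unitary frame with its derivatives. So, for a Hermitian form $Q$ on $\c^3$, the function $h_Q=Q(W,W)$ satisfies
\begin{equation}\label{herm}
\Delta h_Q=6h_Q+2\,{\rm tr}\,Q.\qquad\mbox{In particular}\quad\Delta\rho^2=6\rho^2-2.
\end{equation}

\subsection{Fillings and rulings}

Let $\Lambda$ be a smooth oriented Legendrian link. The cone over $\Lambda$ is the union of the rays from $o$ to $\Lambda$. A {\em filling} of $\Lambda$ is a proper branched minimal Lagrangian immersion of an oriented, possibly disconnected surface of finite type with the following property: outside a compact set it is the normal graph over the cone of a section tending to zero in $C^1$, and it induces the orientation of $\Lambda$. Surfaces are taken up to reparametrization. We call a surface {\em nonsingular} if it has no branch points and its lift is injective. It may have double points in $X$.

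Suppose $\Lambda\subset\r^3$. We choose the phase of $\Omega$ so that along any filling $\theta$ tends to $\arg(x'+iy')$ at infinity. A {\em grading} of $\Lambda$ is a continuous real determination of this angle. Writing it as $\arctan(d^2z/dx^2)-\pi\mu$ identifies it with a Maslov potential $\mu$ on the front in the $xz$-plane. A filling is {\em graded} if $\theta$ has a real determination which tends to the grading.

A {\em graded normal ruling} of a generic front is a set of crossings, called switches, between strands of equal potential. Resolving them must split the front into eyes, each with two cusps and no self-crossing. The two eyes at a switch must be distinct, and nested or disjoint near it. Its Euler characteristic $\chi$ is the number of eyes minus the number of switches. The polynomial $R(\Lambda)=\sum\z^{-\chi}$ is an invariant of graded Legendrian links [ChP].

We write fronts as words in left cusps $l_m$, right cusps $r_m$ and crossings $b_m$, numbering strands from the top. Let $\Lambda_1,\dots,\Lambda_4$ agree except for the tangles
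\begin{equation}\label{tangles}
l_{m+1}b_m,\qquad l_mb_{m+1},\qquad l_{m+1},\qquad l_m.
\end{equation}
Let $d$ be the potential of the incoming strand minus that of the lower branch of the cusp in $\Lambda_1$. Then $\Lambda_3$ inherits a grading only if $d=1$, and $\Lambda_4$ only if $d=0$. We give the value $0$ to a link which does not. By [R] (see [LR] for the graded statement), {\em the following rules determine any invariant of graded links, and $R$ satisfies them:}
\begin{description}
\item[(R1)] $R(\Lambda_1)-R(\Lambda_2)=\z\,(R(\Lambda_3)-R(\Lambda_4))$.
\item[(R2)] $R$ vanishes on a front with a zigzag.
\item[(R3)] $R$ is multiplicative under split unions and equals $\z^{-1}$ on an $\r$-circle.
\end{description}

\section{Fillings with symmetries}

\subsection{Area estimates}

We need to perturb the metric and to use a boundary condition which passes to limits. A {\em perturbation} is a smooth function $\phi$ on $X$ which is $O(e^{-5r})$ with all its derivatives. We use the isometry invariant norm $\|\phi\|=\int_X\sup_{B(p,1)}(|\phi|+|d\phi|)\,dp$.

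A {\em solution} for $(\Gamma,\phi)$ is a proper branched immersion $f$ of an oriented surface of finite genus, minimal for $e^{2\phi}g$, with $|s|\le1$, such that
\begin{description}
\item[(i)] $\limsup_{R\to\infty}\Area\,f^{-1}B(p,R)/\cosh R\le\ell_p(\Gamma)$ for every $p$;
\item[(ii)] the boundary of $f$, as a current in $\c^2$, is $\Gamma$.
\end{description}
By (i) the Euclidean area is finite, so (ii) makes sense. By the coarea formula and the lower semicontinuity of mass, the lower limit in (i) is at least the visual length of the boundary. So (i) says that sheets do not cancel at infinity. Fillings are solutions with $\phi=0$.

\begin{lemma}
Given $\ell_0$ there are $\epsilon,C>0$ such that every solution with $\ell(\Gamma)\le\ell_0$ and $\|\phi\|\le\epsilon$ satisfies
\begin{equation}\label{area}
\Area\,f^{-1}B(p,R)\le(\cosh R-1)\,\ell_p(\Gamma)+C\|\phi\|.
\end{equation}
It has no closed components, $\ell_p(\Gamma)\ge1/C$ for $p\in f(\Sigma)$, and its lift has area at most $C$ over each unit ball. If $\phi=0$, it is Lagrangian.
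\end{lemma}

\pf We follow the monotonicity argument of [An]. Let $d$ be the distance to $p$ and $\varrho=\cosh d$. Since the curvature is at most $-1$, we have $\Delta\varrho\ge2\varrho-|H|\sinh d$. This excludes closed components, and it gives
\[
{\rm div}\frac{\nabla\varrho}{\varrho^2-1}\ge-\frac{|H|}{\sinh d},\qquad{\rm div}\frac{\nabla\varrho}{\varrho+1}\ge1-|H|.
\]
Let $F(R)=(\sinh R)^{-1}\int_{d=R}|\nabla d|$. By (i) and the coarea formula, $\liminf F\le\ell_p$. The first inequality then gives $F(R)\le\ell_p+(\sinh R)^{-1}\int|H|$, and the second gives
\[
\Area\,f^{-1}B(p,R)\le(\cosh R-1)F(R)+\int|H|\le(\cosh R-1)\ell_p+2\int|H|.
\]
The integral is finite by (i). Using the case $R=1$ we get $\int|H|\le C\|\phi\|(\ell_0+\int|H|)$, which proves (\ref{area}) for small $\epsilon$. If $p\in f(\Sigma)$, the area in $B(p,1)$ is bounded below, and so is $\ell_p$.

By (\ref{angle}), for $\eta$ with compact support,
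\begin{equation}\label{weak}
\int\langle\nabla s,\nabla\eta\rangle+6\int\eta\tanh s\le C\int|H||\nabla\eta|.
\end{equation}
Taking for $\eta$ the product of $s$ and the square of a cutoff function, we bound $\nabla s$ locally in $L^2$. Then (\ref{angle}) bounds $u^*\alpha$, and hence the area of the lift.

Finally let $\phi=0$, and suppose $\sup s>0$. As $\Delta\log\rho$ is bounded, for small $\kappa>0$ the function $s-\kappa\log\rho$ is strictly subharmonic near its maximum, which is impossible. The same applies to $-s$.\fin

From now on perturbations are {\em small}: $\|\phi\|\le\epsilon$, where $\ell_0$ bounds all the contours under discussion. Since $\ell_p(\Gamma)\to0$ when $p$ tends to a point of $\s^3\setminus\Gamma$, solutions accumulate only on $\Gamma$.

\subsection{Invariant solutions}

\begin{proposition}
Let $\phi=0$.
\begin{description}
\item[a)] The only solution for the zero contour is empty, and the only solution for an $\r$-circle is its plane.
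\item[b)] An oriented cross has two solutions: the pair of planes $S_\times$, and a pair of strips $S_\circ$ joining adjacent rays. Both are nonsingular and invariant under dilations, and they satisfy $|\sigma|^2\le4$.
\item[c)] Let $C$ be the real unit circle and $0<\gamma<\pi/2$. The solutions for $C\cup e^{i\gamma}C$ are the pair of planes and, if the circles have opposite orientations, one annulus. They are nonsingular.
\end{description}
\end{proposition}

\pf Let $Q$ be a traceless Hermitian form which vanishes on the null lines over $\Gamma$. Then $h_Q/\rho^2\to0$ along a solution. Applying the maximum principle and (\ref{herm}) to $\pm h_Q-\kappa\rho^2$, and letting $\kappa\to0$, we get $h_Q=0$. As the surface is Lagrangian, the Killing field with Hamiltonian $h_Q$ is tangent to it.

In a), the zero contour is covered by Lemma 1. For the real circle, the forms $\Im(W_i\bar W_j)$ show that the solution is a branched cover of the plane. By (i) and (ii) it has degree one.

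In b), take the ball model in which the rays of the cross are $(\eta\,{\rm sech}\,t,\tanh t)$ with $\eta^4=1$, and let $Q=\Im(W_2\bar W_3)$. Each component covers a surface $(\eta\,{\rm sech}\,t,\tanh t)$, where $\eta$ describes a curve in the unit disc. Weighting the metric of $\c\h^1$ by the length of the orbits, we see that this curve is a geodesic of $(1-|\eta|^2)^{-3}|d\eta|^2$.

In c), let $Q=\Im(W_1\bar W_2)$. Each component covers a surface $\sqrt\eta\,(\cos t,\sin t)$, where $\eta$ is a geodesic of $(1-|\eta|)^{-3}|d\eta|^2$. The radii give the planes. Conversely, in both cases every geodesic gives a minimal Lagrangian surface. These are the examples of [CMU, Theorems 2 and 1] for $n=2$.

Both metrics have the form $d\varrho^2+m(\varrho)^2d\vartheta^2$, with $m'$ strictly increasing from $1$ to $\infty$. By Clairaut's relation, a geodesic on which $\min m=c>0$ sweeps the angle
\[
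2\int_1^\infty\frac{dv}{m'\,v\sqrt{v^2-1}},\qquad m'\mbox{ being taken where }m=cv.
\]
This decreases strictly from $\pi$ to $0$ as $c$ grows. So two different boundary points are joined by exactly one geodesic. The same relation shows that each end is asymptotic in $X$ to the surface over a radius. By (i) and (ii), each ray or circle of $\Gamma$ occurs exactly once as an end, with its orientation. This gives the lists.

The strips of $S_\circ$ are disjoint, the annulus is embedded, and in both pairs of planes the Lagrangian angles differ where the planes meet. Finally, in b) we have $|\sigma|^2=4k^2$, where $k$ is the curvature of $\eta$ in $\c\h^1$. This is a normal derivative of $\log\cosh r$, so $|k|\le1$.\fin

\section{Compactness}

\begin{proposition}
Let $f_n$ be solutions of bounded genus for $(\Gamma_n,\phi_n)$, where $\Gamma_n\to\Gamma$ and $\phi_n\to\phi$ smoothly on compact sets. Then a subsequence converges to a solution $f$ for $(\Gamma,\phi)$. If $f$ is nonsingular, the convergence is smooth, with multiplicity one, on compact sets.
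\end{proposition}

\pf Proper holomorphic curves with locally bounded area and genus, for smoothly converging almost complex structures, have a subsequence converging in Gromov's sense over compact sets [FH]. By Lemma 1 this applies to the lifts. A component of the limit contained in a fibre is constant, because it is proper and $|s|\le1$. We discard these components, and the others define $f$.

The estimate (\ref{area}) passes to the limit and gives (i). It also shows that the Euclidean area of $f_n$ outside $B(o,R)$ is $O(e^{-R})$ uniformly, which gives (ii). The lifts have locally bounded mean curvature in $\cZ$. So the last assertion follows from Allard's theorem [Al] and elliptic regularity.\fin

Consider the families (A), (B), (C), with perturbations which decay uniformly away from the centres. Combining Propositions 1 and 2 with section 2.1, we obtain the following, uniformly for solutions of bounded genus.
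\begin{description}
\item[$(*)$] {\em On a ball of fixed radius far from the centres, a solution is either empty or $C^k$-close, with multiplicity one, to the plane or to one of the surfaces $S_\times$, $S_\circ$ spanning the rescaled contour.}
\end{description}
So a solution for a smooth link is, far out, a graph over the cone which tends to zero with all derivatives. In particular, the solutions with $\phi=0$ are exactly the fillings.

For a crossed link, the model seen along the axis near the singular point is constant by connectedness. We call it the {\em type} of the solution. Two solutions of the same type are asymptotic to each other.

All these surfaces have finite topology, and bounded geometry away from their branch points. Every component contains an open set on which $f$ is an embedding that meets no other sheet. The Euler characteristic $\chi$ is bounded above, and a lower bound for $\chi$ bounds the genus. Gradings of solutions and of crossed links are defined as before, along the smooth part of the contour.

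\begin{proposition}
If $\epsilon$ is small enough, all solutions in these families satisfy $|s|\le1/2$. In cases (A) and (B), for perturbations in a compact set, a sequence of solutions with $\chi\ge\chi_0$ has a subsequence converging to a solution with $\chi\ge\chi_0$. If the limit is nonsingular, the convergence is smooth and uniform up to infinity.
\end{proposition}

\pf By $(*)$, $s\to0$ at infinity. Let $A_k$ be the area of $\{s>k\}$, and put $\eta=(s-k)_+$ in (\ref{weak}). For $k=1/8$ we get $A_{1/4}\le C\int|H|^2\le C$. For $k\ge1/4$ we get $\int|\nabla\eta|^2\le C\epsilon^2A_k$. The Sobolev inequality $\|\eta\|_2\le C\int(|\nabla\eta|+|H|\eta)$ of [HS] then gives
\[
(k'-k)A_{k'}^{1/2}\le C\epsilon A_k,\qquad k'>k.
\]
Stampacchia's iteration yields $A_{1/2}=0$ for small $\epsilon$. The same holds for $-s$.

The rest follows from Proposition 2 and $(*)$. Indeed, the topology changes only in a compact set. There each node raises $\chi$ by $2$, each discarded component lowers it by at most $2$, and there are at least as many nodes as discarded components.\fin

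\section{Deformations}

\subsection{The linear theory}

We work in H\"older spaces $C^{k,a}_0$, the closures of the compactly supported smooth sections. By $(*)$, (\ref{jacobi}) and Proposition 1, the Jacobi operator of an unbranched solution is $\nabla^*\nabla+V$, with $V\ge2$ outside a compact set. By the maximum principle it is Fredholm of index zero from $C_0^{2,a}$ to $C_0^a$. Moreover, bounded eigensections with eigenvalue at most $0$ are $O(e^{-r})$, hence in $L^2$. So the Morse index is finite.

A solution is {\em regular} if it is nonsingular and its Jacobi operator is invertible. Its {\em sign} is $(-1)^{\rm index}$. By (\ref{jacobi}), {\em every nonsingular filling is regular and has sign $+1$.}

We vary $\phi$ by sums $\sum a_i\phi_i$ with $\sum|a_i|<\infty$. Here the $\phi_i$ span a dense subspace of $C^\infty_c(X)$ and are scaled so that these sums are perturbations.

The links near $\Lambda$ are the graphs $\Lambda_h$ of the $1$-jets of functions $h$ on $\Lambda$, which we take in a similar Banach space. The link $\Lambda_h$ is the image of $\Lambda$ under a contactomorphism depending smoothly on $h$. We extend it radially to a diffeomorphism $\Psi_h$ of $X$ equal to the identity on a large ball. By (\ref{polar}), $\Psi_h^*g$ and $\Psi_h^*\omega$ depend smoothly on $h$ in the uniform $C^k$ norms. So, using $\Psi_h\circ f$ as reference surface, a change of the link becomes a smooth change of the equation in fixed Banach spaces.

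Let $f$ be a solution, possibly branched, with lift $u$. Let $D$ be a union of small disjoint conformal discs centred at its branch points. Outside $D$ we split $u^*T\cZ$ into tangent and normal parts. A nearby curve is a normal graph over $\Sigma\setminus D$. The remaining pieces are discs, and we parametrize them conformally by the components of $D$, fixing three boundary points on each. We extend the resulting diffeomorphism of $\partial D$ to a collar by a fixed linear extension operator.

Thus a nearby curve is given by a continuous section $\xi$ of $u^*T\cZ$, of class $C_0^{2,a}$ on either side of $\partial D$. Its tangential part along $\partial D$ is tangent to $\partial D$, vanishes at the chosen points and determines the tangential part outside. The curve is holomorphic when $\cF(\xi)=0$. Here $\cF$ is the Cauchy--Riemann operator on $D$, and its normal component outside $D$. It is smooth in $\xi$ and in the parameters. The space of solutions is separable, so countably many of these charts cover it.

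\begin{lemma}
The derivative of $\cF$ in $\xi$ is Fredholm of index $0$. When $\phi$ is also varied, it is surjective. The conditions that $f$ has a branch point, and that $u$ identifies two points, define transversally cut out problems of index $-2$.
\end{lemma}

\pf Extend the tangent line of $u$ from $\partial D$ over $D$ as a complex line bundle isomorphic to $TD$ and transverse to the vertical. This is possible because $\pi_1(\s^3)=0$. Up to compact terms, the derivative splits into two operators.

The first is $\bar\partial$ on the vector fields of $D$ which are tangent to the boundary and vanish at the chosen points. It is invertible. The second is a Cauchy--Riemann operator over $\Sigma$ on the quotient bundle, which is the sum of a horizontal and a vertical line. Its entry from the vertical to the horizontal line is the isomorphism of section 2.2, which the same formula extends over $D$. Eliminating the vertical component leaves a second order operator with the symbol of the Laplacian, equal to the Jacobi operator outside a compact set. So the index is $0$.

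To impose a condition at a moving point, we centre a disc of $D$ there and fix only one of its boundary points. This raises the index by $2$. The vanishing of $df$ at one centre is $4$ equations, and the equality of $u$ at two centres is $6$. Both problems have index $-2$.

The range is closed, so it suffices to show that it is dense. Take smooth data with compact support. On each small disc we can solve the linear equation with the prescribed value or first derivative at the centre. We correct the boundary conditions by adding $du(Y)$, where $Y$ is a holomorphic vector field, vanishing at the centre if the disc is marked. We then extend the section so that the outer equation holds to infinite order along $\partial D$. What remains is a limit of sections with compact support in $\Sigma\setminus D$.

A functional annihilating the range restricts on $\Sigma\setminus D$ to a solution of the adjoint equation. Consider an open set where $f$ is embedded and meets no other sheet. There the horizontal part of any compactly supported datum is matched by a vertical variation. The vertical part is matched by varying $\phi$, since $\nabla^\perp\phi$ is arbitrary. So the functional vanishes on such sets. Every component contains one, and unique continuation finishes the proof.\fin

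\begin{theorem}
Let $\Lambda$ be a graded link. For generic small $\phi$ all solutions are regular. Whenever the solutions with Euler characteristic at least $\chi$ are regular, they are finite in number, and the signed number $n_\chi(\Lambda)$ of the graded ones with Euler characteristic $\chi$ depends only on the graded Legendrian isotopy class of $\Lambda$. The assertions on regularity and finiteness also hold for crossed links.
\end{theorem}

\pf Generic regularity follows from Lemma 2 and the Sard--Smale theorem. Finiteness follows from Proposition 3.

Join two choices by a path of links and small perturbations, and perturb $\phi$ generically over the open interval. The singular solutions along the path form problems of index $-1$, so there are none. The solutions therefore form a $1$-manifold; the bound $|s|\le1$ is never attained. Its part with a given $\chi$ is compact by Proposition 3, because every limit is nonsingular. Being graded is constant on each component. As usual [Wh], the sign orients this $1$-manifold relative to the interval, so the counts at the two ends agree. We apply this first with $\Lambda$ fixed, to make $\phi$ as small as needed, and then along an isotopy.\fin

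We put $N(\Lambda)=\sum_\chi n_\chi(\Lambda)\,\z^{-\chi}\in\mathbb{Z}((\z))$.

\subsection{Generic links}

We now remove the perturbation. Let $f$ be a filling of $\Lambda$, given far out by a section $\xi$ over the cone. The cone has second fundamental form $O(e^{-r})$, so
\[
(\nabla^*\nabla+5)\xi=O(e^{-r})+o(1)\,|\xi|_{C^2}.
\]
The maximum principle and Schauder estimates show that $\xi$ decays exponentially with its derivatives. In this subsection $x$ is the arc length of $\Lambda$ and $y=2e^{-r}$. Then, for some $0<\delta<1$,
\[
\Delta-6=P+O(y^\delta),\qquad P=y^2(\partial_x^2+\partial_y^2)-6,
\]
where the error is of second order in $y\partial_x$ and $y\partial_y$.

By (\ref{herm}), $\Delta\rho^b\le3b\rho^b$ for $0\le b\le2$. Using these barriers, for each smooth $h$ on $\Lambda$ there is a unique $v_h$ with $\Delta v_h=6v_h$ and $v_h/\rho^2\to h$. It satisfies $|v_h|\le C\rho^2\sup|h|$. The next lemma is a form of unique continuation at infinity (compare [M]).

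\begin{lemma}
Let $p_i$ be finitely many points of $\Sigma$, and let $\partial$ be the holomorphic derivative in conformal coordinates. The numbers $v_h(p_i)\in\r$ and $\partial^jv_h(p_i)\in\c$, $1\le j\le j_0$, can be prescribed arbitrarily.
\end{lemma}

\pf Otherwise a nonzero real combination $T$ of these functionals annihilates all the $v_h$. Let $G$ be the solution of $d*dG-6G\,dA=T$ which is bounded at infinity. The barrier $y^3-Cy^{3+\delta}$ gives $G=O(y^3)$, so $PG=O(y^{3+\delta})$. On each end, the Fourier coefficients of $G$ in $x$ are therefore $G_k=c_ky^3+O(y^{3+\delta})$. Green's formula for $G$ and $v_h$, with $h=e^{-ikx}$ on that end and $h=0$ on the others, gives $c_k=0$.

For $\kappa>3$ and $w$ with compact support in $y>0$, we claim that in $L^2(dx\,dy/y)$
\begin{equation}\label{carleman}
\|y^{-\kappa}w\|\le C_\kappa\|y^{-\kappa}Pw\|,\qquad\mbox{with }C_\kappa\to0\mbox{ as }\kappa\to\infty.
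\end{equation}
To see this, put $y=e^t$ and $w=e^{\kappa t+ikx}\psi(t)$. Then $P$ becomes $S+(2\kappa-1)\partial_t$, where $S=\partial_t^2+m-k^2e^{2t}$ and $m=\kappa^2-\kappa-6>0$. If $E$ denotes the norm of the image of $\psi$, integration by parts gives
\[
E^2=\|S\psi\|^2+(2\kappa-1)^2\|\psi'\|^2+2(2\kappa-1)\|ke^t\psi\|^2 .
\]
Hence $m\|\psi\|^2=\langle S\psi,\psi\rangle+\|\psi'\|^2+\|ke^t\psi\|^2\le E\|\psi\|+E^2$, which proves the claim.

Suppose $G\in y^\kappa L^2$ with $\kappa+\delta>3$; this holds for $\kappa=3-\delta/2$. By elliptic estimates $PG\in y^{\kappa+\delta}L^2$. Since $c_k=0$, variation of constants puts each $G_k$, with two derivatives in $t$, in $y^{\kappa+\delta}L^2$. So (\ref{carleman}) applies to each mode of $G$ after a cutoff, and summing gives $G\in y^{\kappa+\delta}L^2$. By induction $G$ vanishes to infinite order at $y=0$.

The conformal structure is H\"older continuous up to $y=0$. So each end has isothermal coordinates, on a flat cylinder, in which the new $y$ is comparable with the old one. In them $|PG|\le C|G|$. Letting $\kappa\to\infty$ in (\ref{carleman}) shows that $G=0$ near infinity, and hence away from the $p_i$. Then $G$ is a combination of derivatives of Dirac masses, so the principal symbol of $T$ at some $p_i$ is divisible by that of the Laplacian. This is false, as that symbol is a nonzero harmonic polynomial.\fin

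\begin{theorem}
For $\Lambda$ in a residual set of smooth Legendrian links, all fillings, for all orientations of $\Lambda$, are nonsingular.
\end{theorem}

We call such links {\em regular}.

\medskip
\pf For each $\chi_0$ the condition on the fillings with $\chi\ge\chi_0$ is open, by Proposition 3. We prove density, keeping $\phi=0$.

Let $(\xi,\dot h)$ be in the kernel of the derivative of $\cF$ at a filling. Let $\Xi$ be the total variation of the lift, including that of $\Psi_h$. Since $u^*ds=u^*\alpha=0$, the quantities $\beta=\omega(\Xi,df)$, $ds(\Xi)$ and $\alpha(\Xi)$ do not depend on the tangential part of $\Xi$. So they are smooth on $\Sigma$.

The form $\beta$ is in the kernel of (\ref{jacobi}). Hence $ds(\Xi)=*d\beta$ is a bounded solution of $\Delta v=6v$, and it vanishes. It follows that $\beta=dv$, where $v=-d^*\beta/6$ is a multiple of $\alpha(\Xi)$ and $\Delta v=6v$. By (\ref{polar}), $v/\rho^2$ tends to the product of $\dot h$ and a fixed nowhere vanishing function.

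Let the branch points $p_i$ have orders $k_i$, and put $k=\sum k_i$. If $\dot h=0$, then $v=0$. So $\xi=du(Y)$ on $D$, where $Y$ is a meromorphic vector field with poles of order at most $k_i$, satisfying our boundary conditions. These fields form a space of real dimension $2k$. By Lemma 2, the cokernel of the derivative in $\xi$ has dimension at most $2k$.

On the other hand, $\beta$ vanishes to order $k_i$ at $p_i$. So $\dot h$ can occur only if $\partial^jv(p_i)=0$ for $1\le j\le k_i$. By Lemma 3 these are $2k$ independent conditions. Hence the variations $\dot h$ fill the cokernel, and the fillings of all the $\Lambda_h$ form a manifold. Moreover, the branched fillings are critical points of its projection to $h$. By the Sard--Smale theorem they do not occur for generic $h$.

The lifts of unbranched fillings lie in the $5$-manifold $\{s=0\}$. The normal variation of the lift at $p$ is given by $(v(p),dv(p))$, and by Lemma 3 it can be prescribed at two points. So $u(p_1)=u(p_2)$ is a transverse condition of codimension $5$ on a $4$-dimensional set of pairs. It does not occur for generic $h$.\fin

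\section{The number of minimal Lagrangian fillings}

\begin{theorem}
A regular graded link $\Lambda$ has finitely many graded fillings $f:\Sigma\to\c\h^2$, and
\[
\sum_f\z^{-\chi(\Sigma)}=R(\Lambda).
\]
\end{theorem}

All signs are positive, so the left side is $N(\Lambda)$. We will prove that $N$ satisfies (R1)--(R3). For a graded crossed link $O$ with a generic perturbation $\phi_O$, let $N_m(O)$ be the signed sum of $\z^{-\chi}$ over its graded solutions of type $m\in\{\times,\circ\}$.

\begin{proposition}
If the gradings of $O$ and $T$ agree on the four rays, then
\[
N(O\#_cT)=\z^2\sum_mN_m(O)N_m(T).
\]
\end{proposition}

\pf Fix $\chi_0$ and use the perturbation $\phi_O+\phi_T\circ\delta_c^{-1}$. The difference $b$ of the Busemann functions of $0$ and $\infty$ has bounded derivatives, and dilations add constants to it. Let $f_O$ and $f_T$ be solutions of the same type $m$. Consider a slab of width one in $b$, halfway between the centres. By $(*)$, both $f_O$ and $\delta_cf_T$ are graphs over $S_m$ on this slab, with norms tending to zero as $c\to0$. Interpolating there gives a surface $f'_c$ with $\chi=\chi_O+\chi_T-2$. Its mean curvature in the perturbed metric tends to zero in $C_0^a$.

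The Jacobi operators of the $f'_c$ have uniformly bounded inverses. Otherwise a pointed limit would give a nonzero bounded Jacobi field on $f_O$, on $f_T$, on $S_m$ or on a plane. The first two are regular, and on the last two $V\ge3$.

The implicit function theorem now gives exactly one solution in a $C^{2,a}$ ball about $f'_c$ whose radius is independent of $c$. It is regular, and it is graded exactly when $f_O$ and $f_T$ are. Its index is the sum of theirs, because eigensections with negative eigenvalue decay exponentially away from the centres.

Conversely, take solutions with $\chi\ge\chi_0$ and $c\to0$. By Proposition 2, a subsequence converges near the two centres to solutions $f_O$ and $f_T$. The convergence is smooth because these are regular. Elsewhere $(*)$ applies, and the type is constant along the axis between the centres. So the solutions are uniformly close to $f'_c$, and they are the ones constructed above. Only finitely many pairs contribute for each $\chi_0$.\fin

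\noindent{\it Proof of Theorem 3:\/} An $\r$-circle has $N=\z^{-1}$ by Proposition 1. A split link can be taken to be $\Lambda'\cup\delta_c\Lambda''$, where $\Lambda'$ and $\Lambda''$ are regular and avoid $0$ and $\infty$. As $c\to0$, its visual length tends uniformly to zero on the level set of $b$ halfway between them. By Lemma 1 no filling meets this level set. So its fillings are the disjoint unions of fillings of the two links. This proves (R3).

For (R2), insert a zigzag, dilated by $c$, in a segment of the $x$-axis. Suppose there were fillings with $\chi\ge\chi_0$ for a sequence $c\to0$. Rescaling and using Proposition 2, we would get a filling of the $x$-axis with one zigzag. This is a smooth knot in $\s^3$ with rotation number $\pm1$. But the Lagrangian angle with respect to $dw_1\wedge dw_2$ maps the filling to the circle, so its degree on the boundary is zero. This degree is the rotation number, a contradiction.

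For (R1), consider the singular front in which the strand $z=0$ passes through the cusp $(x,y,z)=(t^2,t,2t^3/3)$. The contactomorphism
\[
(x,y,z)\mapsto(x-y^2,\,y,\,z-2y^3/3)
\]
carries these two curves to the cross. The four tangles (\ref{tangles}) are obtained by changing this front near the origin. So $\Lambda_j$ is isotopic to $O\#_cT_j$, where the crossed links $T_j$ depend only on $d$, and $O$ depends on the rest of the front. For any finite number of choices of $O$ we may use the same perturbations for the $T_j$.

By Proposition 4, for a fixed $d$ the vectors
\[
{\bf N}=(N(\Lambda_1),N(\Lambda_2),N(\Lambda_3),N(\Lambda_4))
\]
therefore span a space over $\mathbb{Q}((\z))$ of dimension at most $2$. The dimension is at most $1$ unless the grading of the four rays extends over $S_\circ$. The parity of $d$ determines the surface $S_\circ$, and $\theta$ changes by a fixed amount across each of its strips. So the grading extends for at most one odd and one even value of $d$.

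We compute some of these vectors. Closing the tangles as $l_1\cdot(\ )\cdot r_2r_1$ with $m=1$, and then reflecting this front vertically, we get
\[
A=(\z^{-1},0,\z^{-2},0)\ \ \mbox{for }d=1,\qquad B=(0,\z^{-1},0,\z^{-2})\ \ \mbox{for }d=0.
\]
Indeed, these closures are a standard unknot, a stabilized unknot and an unlink.

The front $l_1l_3b_2b_2r_3r_1$ is the union of the standard unknot and its Reeb translate, which is the link of Proposition 1 c). Let $e$ be the difference of the potentials at its left crossing. The two planes are graded for every $e$, and the annulus is graded for exactly one value $e_0$. Closing the tangles as $l_1\cdot(\ )\cdot b_2r_3r_1$ with $m=2$ gives this link with $e=d-1$, an unlink, a standard unknot and a stabilized unknot. Together with the reflected front, where $e=-d$, this gives for every $d$
\[
C=(\z^{-2}+\delta_{d-1,e_0},\ \z^{-2},\ \delta_{d,1}\z^{-1},\ 0),\qquad
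C'=(\z^{-2},\ \z^{-2}+\delta_{-d,e_0},\ 0,\ \delta_{d,0}\z^{-1}).
\]
The vectors $A,C$ are independent for $d=1$, and $B,C$ are independent for $d=0$. So these are the two values of $d$ for which the dimension is $2$.

We claim that $e_0=0$. Otherwise take $d=e_0+1\neq1$. If $d\neq0$, then $C,C'$ are independent, and if $d=0$, then $B,C,C'$ are independent. Both contradict the bound on the dimension.

It follows that the vectors ${\bf N}$ lie in the span of $C$, together with $A$ if $d=1$ or $B$ if $d=0$. Each of these satisfies (R1). Hence $N=R$.\fin

\section{Minimal representatives}

\subsection{Branes}

Let $k$ be a field with $q$ elements. Sheaves are complexes of sheaves of $k$-vector spaces, and $\Hom$ is derived. We identify a Legendrian $L\subset J^1M$, with coordinates $({\bf x},{\bf p},t)$, with the positive multiples of the covectors $dt-{\bf p}\,d{\bf x}$ on $M\times\r$. A sheaf is {\em carried} by $L$ if its singular support lies in $L$ outside the zero section. It is {\em simple} if, where the front is a graph $t=\psi$, it agrees with $k_{\{t\ge\psi\}}[m]$ modulo constant sheaves. The integers $m$ amount to a grading of $L$, namely ${\rm tr}\arctan{\rm Hess}\,\psi+\pi m$. For a link, $t=z$ and $m=-\mu$.Let $\cS(\Lambda)$ be the $\infty$-groupoid of compactly supported simple sheaves on $\r^2$ carried by $\Lambda$, with its grading. The homotopy cardinality of such a groupoid is
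\[
|\cS|=\sum_{[F]}\frac{1}{|{\rm Aut}\,F|}\cdot\frac{|{\rm Ext}^{-1}(F,F)|\,|{\rm Ext}^{-3}(F,F)|\cdots}{|{\rm Ext}^{-2}(F,F)|\,|{\rm Ext}^{-4}(F,F)|\cdots}.
\]
These sheaves form the augmentation category of $\Lambda$ [NRSSZ], and so by [NRSS]
\begin{equation}\label{card}
|\cS(\Lambda)|=q^{tb(\Lambda)/2}\,R(\Lambda)\big|_{\z=q^{1/2}-q^{-1/2}},
\end{equation}
where $tb$ is the Thurston--Bennequin number.

We identify $X$ with $T^*M$, $M=\r\times\r^+$, by ${\bf x}=(x,\tau)$ and ${\bf p}=(\tau y,z)$. Then $\omega=d{\bf x}\wedge d{\bf p}$. Since $d\theta=-6\lambda$, a graded filling $f$ has the Legendrian lift $L_f\subset J^1M$ given by
\begin{equation}\label{lift}
t=\tau z+\theta/6.
\end{equation}
It is embedded if $f$ is nonsingular. A {\em brane} on $f$ is a simple sheaf carried by $L_f$, with the grading determined by $\theta$, which vanishes for small $\tau$. Let $\cS(f)$ be the $\infty$-groupoid of branes.

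Identify a neighbourhood of $\Lambda$ with one of the zero section of $J^1\Lambda$, preserving the contact form. For large $\tau$, the lift $L_f$ is then the $1$-jet graph of a function $u_f$ on $\Lambda\times(\tau_0,\infty)$. As $f$ is asymptotic to the cone and $\lambda$ has constant norm, $\tau\partial_\tau u_f\to0$. So by (\ref{lift}), $6u_f$ tends to the grading of $\Lambda$.

In the coordinate $t/\tau$, the slice of $L_f$ at level $\tau$ is the graph of the $1$-jet of $u_f/\tau$. It is isotopic to $\Lambda$ by scaling this function to zero. Restricting a brane to the slice and transporting it along this isotopy, by (S1) below, defines its {\em boundary value}
\[
\partial:\cS(f)\longrightarrow\cS(\Lambda).
\]

\begin{theorem}
Let $\Lambda$ be a regular graded link and $k$ a finite field. Then
\[
\partial:\coprod_f\cS(f)\longrightarrow\cS(\Lambda)
\]
is an equivalence, where $f$ runs over the graded minimal Lagrangian fillings of $\Lambda$. In particular, each object of $\cS(\Lambda)$ is the boundary value of a brane on exactly one filling, and this brane is unique up to isomorphism.
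\end{theorem}

We use the calculus of singular supports of [KS, Chapter V] and three further facts. For a function $a$ on $M$, let $T_a$ be the translation $t\mapsto t+a$. Our sheaves have natural continuation maps $G\to T_aG$ for $a\ge0$.
\begin{description}
\item[(S1)] [GKS] For a compactly supported Legendrian isotopy, restriction from the sheaves carried by its trace to those carried by any of its members is an equivalence. This also holds for our noncompact families. Their ends are traces of isotopies of links, so by the case of links they can be cut off and made independent of the parameter.
\item[(S2)] Let $F,G$ be carried by $L$, and let $a>0$ be such that $L\cup T_{ca}L$, $0<c\le1$, is an isotopy as in (S1). Then $\Hom(F,G)\cong\Hom(F,T_aG)$. This follows from (S1), since $G=\lim_{c\downarrow0}T_{ca}G$.
\item[(S3)] ([G, Parts 10 and 11], [KL]) On a graded Legendrian surface $L$ with no closed components, the simple microlocal sheaves form a torsor over the rank one local systems. For a sufficiently small positive translation $T_a$, doubling embeds them fully faithfully in the sheaves carried by $L\cup T_aL$ and supported in the band swept by the front. The grading on $L$ is the given one, and on $T_aL$ it is shifted by $[-1]$. The construction is local, so it applies when the end is a product in the coordinate $t/\tau$ and $a$ is a small multiple of $\tau$.
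\end{description}

\subsection{Reeb chords}

By Theorem 3 there are finitely many lifts $L_1,\dots,L_n$. They are real analytic and distinct. So for $i\neq j$, after exchanging them if necessary, some vertical segment crosses the front of $L_i$ only at its midpoint, transversally, and misses the front of $L_j$. Choose $\varepsilon>0$ such that these segments are longer than $8\varepsilon$ and the Reeb chords of each $L_i$ are longer than $4\varepsilon$. This is possible because the chords of $L_i$ lie in a compact set.

We make two changes which, by (S1), do not affect the theorem.

First, the functions $u_f$ have the same limit. So we can interpolate far out to make them all equal, keeping their differences below $\varepsilon/2$, and still further out to make them zero. The ends are then conical, and $\partial$ is restriction to a far slice.

Second, we make a small generic perturbation in a compact set. Then the chords of length at least $\varepsilon$ between any two lifts are nondegenerate, and their lengths are distinct and different from $\varepsilon$ and $2\varepsilon$. Over a small disc $U\subset M$ about each of them, the two fronts are unions of disjoint graphs, and only one pair of graphs is at that vertical distance.

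Let such a chord, of length $a\ge\varepsilon$, go up from the sheet $(\psi_1,m_1)$ of $L_j$ to the sheet $(\psi_0,m_0)$ of $L_i$. Its {\em degree} is
\[
\nu={\rm ind\,Hess}(\psi_1-\psi_0)+m_0-m_1.
\]
This is the Maslov index of a pair of graded Lagrangian planes, and it can be computed with any compatible complex structure. With that of $X$ we get $\pi\nu=\theta_0-\theta_1+\gamma_1+\gamma_2$, where $\gamma_1,\gamma_2\in(0,\pi)$ are the angles from the first plane to the second. By (\ref{lift}), $\theta_0-\theta_1$ equals $6a$ up to an arbitrarily small error from the perturbation. Hence
\begin{equation}\label{degree}
\nu\ge1.
\end{equation}
This is the point at which minimality and the sign of the curvature enter.

When we raise $T_aL_j$ through $L_i$ at a chord, we may raise it only over a compact part of $U$. The rest of the motion is an isotopy.

\subsection{Uniqueness}

\begin{lemma}
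The functor in Theorem 4 is fully faithful.
\end{lemma}

\pf Let $F$ and $G$ be branes on $L_i$ and $L_j$. By (S1), $\Hom(F,T_aG)$ changes, for $a\ge\varepsilon$, only at the lengths of chords. Over $U$, both sheaves are iterated extensions of sheaves $k_{\{t\ge\psi\}}[m]$, and
\[
\Hom(k_{\{t\ge\psi_0\}},k_{\{t\ge\psi_1+a\}})=C^*(U,\{\psi_1+a<\psi_0\}).
\]
By Morse theory, the cone of the continuation map across a chord is $k[-\nu]$. By (\ref{degree}), the groups $H^l\Hom(F,T_aG)$ with $l\le0$ are therefore independent of $a\ge\varepsilon$.

Take $a$ very large, and let $E$ be the direct image of ${\cal H}om(F,T_aG)$ on the $\tau$-line. A nonzero covector in its singular support comes from points of $L_i$ and $T_aL_j$ with the same $(x,y,\tau,t)$. It is a positive multiple of $(z_0-z_1)d\tau$, where $z_0,z_1$ are their $z$-coordinates. Such points exist only on the conical ends, where $z_0-z_1=a/\tau>0$. By the microlocal Morse lemma, the sections of $E$ are determined by their restriction to any half-line $(\tau_1,\infty)$. For large $\tau_1$, (S1) and (S2) identify this restriction with $\Hom(\partial F,\partial G)$. Thus, for $a=\varepsilon$ and $a=2\varepsilon$,
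\begin{equation}\label{hom}
H^l\Hom(F,T_aG)\cong H^l\Hom(\partial F,\partial G),\qquad l\le0.
\end{equation}
If $i=j$, this and (S2) show that $\partial$ is fully faithful on $\cS(f)$.

Suppose $i\neq j$ and $\partial F\cong\partial G$. By (\ref{hom}), the isomorphism and its inverse come from maps $F\to T_\varepsilon G$ and $G\to T_\varepsilon F$. Both composites agree with the continuation maps on the end, hence everywhere, again by (\ref{hom}). On the vertical segment chosen above, with midpoint $0$, we obtain maps of stalks
\[
F_{3\varepsilon}\to G_{2\varepsilon}\to F_\varepsilon\to G_0\to F_{-\varepsilon}\to G_{-2\varepsilon}\to F_{-3\varepsilon}.
\]
The composite of any two consecutive maps is an isomorphism, except possibly $F_\varepsilon\to F_{-\varepsilon}$. This forces all the maps to be isomorphisms. But $F_\varepsilon\to F_{-\varepsilon}$ is not one, since $F$ is simple.\fin

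\subsection{Existence}

\begin{lemma}
Each graded filling satisfies $|\cS(f)|\ge(q-1)^{-\chi}\,q^{(tb(\Lambda)+\chi)/2}$.
\end{lemma}

\pf Write $L=L_f$. Choose positive functions $a_v$ on $M$, $v\ge0$, which are nondecreasing in $v$ and tend to infinity locally uniformly. We take a smoothing of $\max(v,\varepsilon'\tau)$, with $\varepsilon'$ very small, so that $a_0=\varepsilon'\tau$. We modify it so that the crossing at each chord takes place over $U$ only, with positive speed. Then $T_{a_v}L$ meets $L$ once for each chord, and the traces of $L$ and of $T_{a_v}L$ in $J^1(M\times[0,\infty))$ are disjoint.

Let $\cG_0$ be the groupoid of doubles in (S3). Its cardinality is that of the rank one local systems on $\Sigma$, namely $(q-1)^{-\chi}$. Let $\cG_v$ be the groupoid of sheaves over $[0,v]$ which are carried by the union of the two traces and start in $\cG_0$. By (S1), $\cG_v$ changes only at the crossings. We claim that across a chord of degree $\nu$ the restriction map has fibres $K(k,\nu-1)$.

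Let $[0,1]$ be the time interval of the crossing. The fronts are stationary outside a compact part of $U$, and over $U$ all their sheets but two are disjoint. Sheaves glue, so it suffices to treat a slab over $U\times[0,1]$ containing only these two sheets, and to compare it with its initial slice. Their microstalks are $A=k[m_0]$ and $B=k[m_1-1]$. Put $\varphi=\psi_1+a_v-\psi_0$.

A sheaf on the slab is an extension of the constant sheaf given by its bottom stalk by a sheaf which vanishes at the bottom. The class of this extension involves only the local system at the top, whose base is contractible both for the slab and for its slice. So we may assume that the bottom stalk is zero.

Along $\varphi=0$, the condition on the singular support says that the top stalk splits as $A\oplus B$. On each side of $\varphi=0$ the sheaf is an extension of the lower sheet by the upper one. So, once the microstalks are trivialized, the sheaves over a base $Y$ form the space associated with the complex
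\[
C^*(Y,\{\varphi\le0\})\otimes\Hom(A,B[1])\ \oplus\ C^*(Y,\{\varphi\ge0\})\otimes\Hom(B,A[1]).
\]
We compare $Y=U\times[0,1]$ with $Y=U\times\{0\}$. Since $\varphi$ is nondecreasing in $v$, the set $\{\varphi\le0\}$ retracts to its initial slice, and the first summand does not change. The set $\{\varphi\ge0\}$ retracts to its final slice. This is obtained from the initial one by attaching a cell of dimension $2-{\rm ind\,Hess}(\psi_1-\psi_0)$. As $\Hom(B,A[1])=k[m_0-m_1+2]$, the cone of the restriction is $k[\nu]$. By (\ref{degree}) it has no cohomology in degree $0$. So every sheaf extends, and the fibre is $K(k,\nu-1)$. This proves the claim, and hence
\[
|\cG_\infty|=(q-1)^{-\chi}q^{D},\qquad D=\sum_{\rm chords}(-1)^{\nu-1}.
\]
The sign $(-1)^{\nu-1}$ is the intersection sign of the double point. The normal bundle of a Lagrangian surface is $JT\Sigma$, with relative Euler number $-\chi$. So $tb(\Lambda)=-\chi+2D$.

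It remains to embed $\cG_\infty$ in $\cS(f)$. A sheaf ${\bf F}\in\cG_\infty$ is locally independent of $v$ for large $v$, and its limit $F$ is a brane. The $dv$-component of its singular support is nonpositive, so there is a natural map ${\bf F}\to F$, where $F$ is regarded as constant in $v$. The cone of this map vanishes locally for large $v$, so its microstalks along the trace of $L$ vanish. It is therefore carried by the other trace, and it has the form $T_{a_v}F'$ with $F'$ carried by $L$.

The map $F\to T_{a_v}F'$ is determined by its value at $v=0$, again by the sign of the $dv$-component. By (S2) this value comes from a map $F\to F'$. The latter is an isomorphism outside the thin band which supports ${\bf F}_0$. So it is an isomorphism on both sides of a smooth piece of the front of each component of $L$. Its cone then has zero microstalks, and it vanishes.

We have shown that ${\bf F}$ is naturally isomorphic to the fibre of the continuation map $F\to T_{a_v}F$. Conversely, for any brane $F$ the limit of this fibre is $F$. So ${\bf F}\mapsto F$ is fully faithful, and $|\cS(f)|\ge|\cG_\infty|$.\fin

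\noindent{\it Proof of Theorem 4:\/} Put $\z=q^{1/2}-q^{-1/2}$. By Lemma 4, Lemma 5, Theorem 3 and (\ref{card}), in this order,
\[
|\cS(\Lambda)|\ \ge\ \sum_f|\cS(f)|\ \ge\ q^{tb/2}\sum_f\z^{-\chi}\ =\ q^{tb/2}R(\Lambda)\ =\ |\cS(\Lambda)|.
\]
So equality holds throughout. Each isomorphism class contributes a positive amount to $|\cS(\Lambda)|$. Hence every object is a boundary value, and the functor is an equivalence.\fin

\begin{remark}
{\rm An embedded exact graded Lagrangian filling with a rank one local system defines an object of $\cS(\Lambda)$ [JT]. By Theorem 4, it is isomorphic in this category to a unique minimal brane. The right-handed trefoil with $tb=1$ has $R=2\z^{-1}+\z$. So a regular representative has three graded fillings, two discs and a punctured torus. Equality holds in Lemma 5, so of its $q^2+1$ objects, $(q-1)^2$ lie on the torus and $q$ lie on each disc. Chekanov's two knots have the same classical invariants, but they have one and two graded rulings respectively [Ch]. They are therefore distinguished by their numbers of graded minimal Lagrangian fillings.}
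\end{remark}

\begin{remark}
{\rm For links which are not regular, the lifts may have nodes or branch points. We have not treated branes on such surfaces, nor objects of higher rank, nor infinite fields. The method uses dimension two in the twistor description and in the local calculation of Lemma 5.}
\end{remark}

\end{document}
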